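\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\bC{\mathbb{C}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\fg{\mathfrak{g}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\ptl{\partial}
\def\ad{\operatorname{ad}}
\def\id{\mathrm{id}}
\def\supp{\operatorname{supp}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\title{Classification of irreducible unitary representations of finite functional dimension for diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the irreducible unitary representations of finite functional dimension of the diffeomorphism group of any manifold are exactly Kirillov's representations, which are induced from jet groups at finitely many points. The proof has parallels with the $A$-cover theory.
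\end{abstract}

\section{Introduction}

Unitary representations of diffeomorphism groups have been studied since the early 1970s, in connection with the orbit method and with nonrelativistic current algebras (cf. \cite{GMS,Is,Ki,VGG}). The full unitary dual is out of reach, but it has a distinguished small part. Kirillov \cite{Ki} constructed representations of \emph{finite functional dimension}, corresponding to finite dimensional coadjoint orbits, by inducing from a jet group at finitely many points. The orbit method predicts that every irreducible unitary representation ``in finitely many variables'' is of this kind. As far as we know, this has not been proved for any manifold. Cocycles over a configuration space given in advance were studied in \cite{Sh}, continuous actions on manifolds were described in \cite{CM}, and generalized positive energy representations in \cite{JN}. The main difficulty in the classification is to recover the configuration space from an abstract representation.

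On the algebraic side, the simple Harish-Chandra modules over the Virasoro algebra were classified in \cite{Ma} (see \cite{CP} for the unitary ones). The $A$-cover theory of Billig and Futorny \cite{BF} settled the case of vector fields on a torus, and Cai, Liu and L\"u \cite{CLL} applied it to the $N=1$ Ramond algebra. For modules of minimal growth with a given action of functions, see \cite{BR}. The argument of \cite{CLL} has three steps. A small module is annihilated by certain differentiators. These operators produce an action of a function algebra $A$. Finally, an $A$-module structure splits the action into a Weyl algebra and a stabilizer, which acts through finite jets.

In this paper we treat the analogous problem for the diffeomorphism group of an arbitrary manifold, and confirm the prediction. These steps have counterparts in our proof: the annihilating operators are products $(g_0-1)\cdots(g_k-1)$ of diffeomorphisms with disjoint supports, $A$ is the algebra of functions on a configuration space, and the Weyl algebra enters through the Stone--von Neumann theorem. There is no standard definition of functional dimension for these groups, so we treat both an intrinsic growth condition (Theorem \ref{main}) and the classical meaning, a realization by differential operators in finitely many variables (Corollary \ref{diffop}). In fact we prove more: an irreducible unitary representation is one of Kirillov's unless it weakly contains the regular representation of the underlying discrete group. This needs no assumption beyond continuity.

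Some ideas come from earlier work. Our notion of rank is modelled on that of Howe \cite{Ho}. Commutators with elements of small support are a standard tool, see \cite{LM}. Lemma \ref{jets} is related to the finite order theorem for natural bundles \cite{ET}, and Lemma \ref{envel} has algebraic relatives for the Witt algebra in \cite{FKK,IS}.

Section 2 contains the definitions and the known facts that we use. In Section 3 we classify the irreducible representations of finite rank. In Section 4 we show that each smallness condition forces finite rank, and deduce the main theorem.

In what follows, $M$ is a connected second countable smooth manifold of dimension $n\ge1$ without boundary. A \emph{ball} in $M$ is the image of an open Euclidean ball under a chart defined near its closure. All $C^r$ norms refer to a fixed locally finite atlas. Hilbert spaces and enveloping algebras are complex, and projections are orthogonal.

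\section{Preliminaries}

For an open set $U\subset M$, let $G_U$ be the group of time-one maps of smooth isotopies that start at the identity and are supported in a compact subset of $U$. Let $\fg_U$ be the Lie algebra of vector fields with compact support in $U$, and write $e^{t\xi}$ for the flow of $\xi\in\fg_U$. Put $G=G_M$ and $\fg=\fg_M$.

\begin{lemm}[{\cite{Th}, \cite[Chapter 2]{Ba}}]\label{frag}
If $U=\bigcup_iU_i$, then $G_U$ is generated by the subgroups $G_{U_i}$. If $U$ is nonempty and connected, then $G_U$ is a nonabelian simple group.
\end{lemm}

A \emph{representation} $(\pi,H)$ of $G$ is always unitary and continuous, that is, $\pi(g_j)\to\pi(g)$ strongly whenever $g_j\to g$ in the $C^\infty$ topology with supports in one compact set. If $\pi$ is irreducible, then $H$ is separable. We call $\pi$ \emph{smooth} if the space $H^\infty$ of vectors with smooth orbit maps is dense. In that case $d\pi(\xi)v=\frac{d}{dt}\big|_{t=0}\pi(e^{-t\xi})v$ makes $H^\infty$ a $U(\fg)$-module.

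Let $\cA(U)$ be the von Neumann algebra generated by $\pi(G_U)$, and let $P_U\in\cA(U)$ be the projection onto the orthogonal complement of the $G_U$-fixed vectors. The algebras attached to disjoint sets commute. We have $\pi(g)-1=(\pi(g)-1)P_U=P_U(\pi(g)-1)$ for $g\in G_U$. By Lemma \ref{frag},
\begin{equation}\label{join}
P_{\bigcup_iU_i}=\bigvee_iP_{U_i},\qquad\text{and clearly}\quad \pi(g)P_U\pi(g)^{-1}=P_{gU}\quad(g\in G).
\end{equation}
The \emph{rank} of $\pi$ is the supremum of the $k$ for which $P_{U_1}\cdots P_{U_k}\ne0$ for some disjoint open sets $U_1,\dots,U_k$. Rank $0$ means that $\pi$ is trivial.

\begin{lemm}\label{test}
Let $U_1,\dots,U_k$ be disjoint balls, $1\neq g_i\in G_{U_i}$ and $0\ne\xi_i\in\fg_{U_i}$. Then $\pi$ has rank less than $k$ if and only if $\prod_i(\pi(g_i)-1)=0$. For smooth $\pi$, this is also equivalent to $\prod_id\pi(\xi_i)=0$.
\end{lemm}
\begin{proof}
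If the rank is less than $k$, then the first product vanishes for all choices of $g_i\in G_{U_i}$, and the second vanishes by differentiation. If the second product vanishes, then integration gives $\prod_i(\pi(e^{t\xi_i})-1)=0$ for all $t$.

So suppose that the first product vanishes. It still vanishes if each $g_i$ is replaced by a conjugate $g$ in $G_{U_i}$. By simplicity, the ranges of these operators $\pi(g)-1$ span a dense subspace of $P_{U_i}H$. Replacing one factor at a time, we get $\prod_iP_{U_i}=0$. The group $G$ is transitive on $k$-element subsets of $M$. Hence any $k$ small balls with disjoint closures can be moved by $G$ into $U_1,\dots,U_k$, in some order. Now \eqref{join} shows that the rank is less than $k$.
\end{proof}

We need two classical results.

\begin{lemm}[see \cite{Va}]\label{classical}
\begin{enumerate}
\item Suppose that a separable Hilbert space carries a continuous unitary representation of $\bR^m$ and a spectral measure on $\bR^m$ that is covariant under translations. Then it is isomorphic to some $L^2(\bR^m;F)$, with the action by translations and the spectral measure given by multiplication.
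\item A Haar measurable unitary representation of a Lie group on a separable Hilbert space is continuous.
\end{enumerate}
\end{lemm}

The next lemma is a familiar smoothing trick (cf. \cite{Ts}).

\begin{lemm}\label{affine}
There is a diffeomorphism from $\bR^n$ onto the open unit ball under which the vector fields $\ptl/\ptl t_i$ and $\xi=\sum_it_i\,\ptl/\ptl t_i$ extend by zero to smooth vector fields on the ambient space.
\end{lemm}
\begin{proof}
Take a radial diffeomorphism $t\mapsto z$, linear near $0$, with $|t|=\exp(\exp(1/w))$ for small $w=1-|z|$. Then $\xi=-w^2e^{-1/w}\ptl_w$ and $\ptl/\ptl t_i=|t|^{-1}(\theta_i\xi+Z_i)$, where $\theta=t/|t|$ and $Z_i$ is a smooth vector field on the sphere. These fields are flat at $w=0$.
\end{proof}

We now describe Kirillov's representations. For $k\ge1$, let $X=X_k$ be the manifold of $k$-element subsets of $M$. For disjoint open sets $U_i$, the \emph{box} $\langle U_1,\dots,U_k\rangle\subset X$ consists of the subsets with one point in each $U_i$. Fix $x_0=\{p_1,\dots,p_k\}\in X$ and balls $W_i\ni p_i$ with disjoint closures. Identify $W_i$ with $\bR^n$ by Lemma \ref{affine}, so that $p_i=0$. Then $O=\langle W_1,\dots,W_k\rangle$ is identified with $\bR^{kn}$, and its translations come from a homomorphism $y\mapsto\tau_y$ of $\bR^{kn}$ into $G$.

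Let $S\subset G$ be the stabilizer of $x_0$. For $q\ge1$, let $J_q$ be the Lie group of $q$-jets along $x_0$ of local diffeomorphisms preserving the set $x_0$. Let $N_q$ be the normal subgroup of $S$ formed by the time-one maps of compactly supported isotopies $(g_t)$ such that every $g_t$ has trivial $q$-jet along $x_0$.

Cutting off Taylor polynomials gives a smooth local section $\lambda$ of $S\to J_q$ with $\lambda(1)=1$. An element of $S$ that is close to the identity and has trivial $q$-jet lies in $N_q$: join it to the identity along the geodesics of a metric that is flat near $x_0$. Hence $L_q=S/N_q$ is a finite dimensional Lie group, and $L_q\to J_q$ is a local isomorphism. We write $[h]$ for the class of $h\in S$ in $L_q$.

Let $(\sigma,F)$ be a continuous unitary representation of some $L_q$, regarded as a representation of $S$. Denote by $T(k,\sigma)$ the representation of $G$ on the square integrable half-densities on $X$ with values in the bundle $G\times_SF$. Over $O$ these form the space $L^2(O;F)$. For $y,gy\in O$, the operator $T(g)$ is given by
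\begin{equation}\label{induced}
(T(g)f)(gy)=|\det g'(y)|^{-1/2}\,\sigma(h(g,y))f(y),\qquad h(g,y):=\tau_{-gy}\,g\,\tau_y\in S.
\end{equation}
The \emph{Kirillov representations} are the trivial representation and the $T(k,\sigma)$ with $\sigma$ irreducible.

Finally we define an analogue of finite Gelfand--Kirillov dimension. For $Z\subset H$, let $\dim_\varepsilon Z$ be the least dimension of a subspace that is within distance $\varepsilon$ of every point of $Z$. Fix a Riemannian metric on $M$. Given a compact set $C$, a number $\rho>0$ and an integer $r$, let $\Gamma_R=\Gamma_R(C,\rho,r)$ be the set of time-one maps of isotopies $(g_t)$ such that
\begin{itemize}
\item $(g_t)$ is supported in $C$, and each $g_t$ moves each point by less than $\rho$;
\item the maps $(t,p)\mapsto g_t^{\pm1}(p)$ have $C^r$ norm at most $R$ on $[0,1]\times C$.
\end{itemize}
An irreducible representation has \emph{finite functional dimension} if there are a vector $v\ne0$ and numbers $\rho,r,d$ such that, for all $C$ and all $\varepsilon>0$,
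\begin{equation}\label{growth}
\dim_\varepsilon\{\pi(g)v\mid g\in\Gamma_R\}=O(R^d)\qquad(R\to\infty).
\end{equation}

\section{Representations of finite rank}

Our first goal is to make the functions on $X_k$ act on a representation of rank $k$. We begin with a local statement in rank one.

\begin{lemm}\label{rankone}
Let $\pi$ be a representation of $G_{\bR^n}$ on a separable Hilbert space, of rank at most $1$ and without nonzero fixed vectors. Then there is a spectral measure $E$ on $\bR^n$ with $E(U)=P_U$ for all open $U$.
\end{lemm}
\begin{proof}
Write points as $(\theta,t)\in\bR^{n-1}\times\bR$, and let $\Sigma=\{t=0\}$. We first prove that
\begin{equation}\label{wall}
P_U=P_{U\setminus\Sigma}\quad\text{for every open }U.
\end{equation}
For a compact set $C$, put $P_C=\bigwedge_{V\supset C}P_V$, with $V$ open. If $C\subset\Sigma$, then the projections $P_{C+(0,t)}$, $t\in\bR$, are unitarily conjugate and mutually orthogonal. By separability, $P_C=0$.

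Let $w$ be fixed by $G_{U\setminus\Sigma}$, and let $z\in U\cap\Sigma$. Choose an open cube $Z=Z'\times(-l,l)$ centred at $z$ with closure in $U$. Let $B$ be the group of diffeomorphisms that are compactly supported in $Z$ and preserve $\theta$. Let $B_0\subset B$ consist of those that fix $\Sigma$ pointwise. Both sets are convex, so they lie in $G_U$.

Let $h\in B_0$ and $\delta>0$. The linear isotopy from $\id$ to $h$ is generated by a time-dependent vector field vanishing on $\Sigma$. Cutting this field off in the variable $t$, we get $h_1\in B_0$ that is supported in $|t|<\delta$ and equals $h$ near $\Sigma$. Then $h_1^{-1}h\in G_{U\setminus\Sigma}$, so
\[
\pi(h)w-w=\pi(h_1)w-w\in P_{Z'\times(-\delta,\delta)}H.
\]
Since $\delta$ is arbitrary and $P_{\overline{Z'}\times\{0\}}=0$, the vector $w$ is fixed by $B_0$.

Take bump functions $\chi$ on $Z'$ and $\beta$ on $(-l,l)$, with values in $[0,1]$ and $\chi(z)=\beta(0)=1$. For small $s>0$, the map $g_s(\theta,t)=(\theta,t+s\chi(\theta)\beta(t))$ lies in $B$. If $0<s'<s$, there is $h\in B_0$ that multiplies $t$ by $s'/s$ on $\supp\chi\times[0,s]$. Then $g_{s'}^{-1}hg_s\in B_0$, and therefore
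\[
\|\pi(g_s)w-w\|=\|\pi(hg_s)w-w\|=\|\pi(g_{s'})w-w\|.
\]
Letting $s'\to0$, we see that $g_s$ fixes $w$. Hence $w$ is fixed by $G_{g_s(U\setminus\Sigma)}$, and $z\in g_s(U\setminus\Sigma)$. As $z$ is arbitrary, Lemma \ref{frag} shows that $G_U$ fixes $w$. This proves \eqref{wall}.

The same holds for every hyperplane $\{t_i=a\}$. Put $e_i(a)=P_{\{t_i<a\}}$. Since the rank is at most $1$, we obtain
\[
P_U=P_{U\cap\{t_i<a\}}+P_{U\cap\{t_i>a\}},\qquad 1-e_i(a)=P_{\{t_i>a\}},
\]
and hence $e_i(a)P_U=P_Ue_i(a)=P_{U\cap\{t_i<a\}}$. By \eqref{join}, $e_1,\dots,e_n$ are commuting continuous resolutions of the identity. Their joint spectral measure agrees with $U\mapsto P_U$ on open rectangles, and so on all open sets.
\end{proof}

From here through Theorem \ref{finiterank}, $\pi$ is irreducible of finite rank $k\ge1$.

\begin{prop}\label{cover}
There is a spectral measure $E$ on $X$ such that $\pi(g)E(Z)\pi(g)^{-1}=E(gZ)$ for all $g\in G$ and all Borel sets $Z$, and $E(\langle U_1,\dots,U_k\rangle)=P_{U_1}\cdots P_{U_k}$ for all disjoint balls $U_i$.
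\end{prop}
\begin{proof}
Let $V=\langle V_1,\dots,V_k\rangle$ be a box of balls. Each $G_{V_i}$ preserves the space $P_{V_1}\cdots P_{V_k}H$ and has no nonzero fixed vector in it. It acts there with rank at most $1$, because $\pi$ has rank $k$. Lemma \ref{rankone} gives $k$ commuting spectral measures. Their product is a projection valued measure $E_V$ on $V$, with $E_V(\langle U_1,\dots,U_k\rangle)=\prod_iP_{U_i}$ for open sets $U_i\subset V_i$.

Let $V'$ be another such box. Every open subset of $V\cap V'$ is a countable union of common sub-boxes. So $E_V$ and $E_{V'}$ agree on the Borel subsets of $V\cap V'$.

If $x\in V$ and $x'\in V'$ are distinct, choose disjoint small balls around the points of $x\cup x'$. They give sub-boxes $Q\ni x$ and $Q'\ni x'$. The product $E_V(Q)E_{V'}(Q')$ involves at least $k+1$ disjoint balls, so it is zero. By compactness, $E_V(Z)E_{V'}(Z')=0$ for disjoint compact sets $Z\subset V$ and $Z'\subset V'$. By regularity the same holds for disjoint Borel sets.

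Thus the $E_V$ glue to a projection valued measure $E$ on $X$, which is covariant by \eqref{join}. The projection $E(X)$ is nonzero and commutes with $\pi(G)$, so $E(X)=1$.
\end{proof}

By Lemma \ref{classical}(1), we may identify $E(O)H$ with $L^2(O;F)$, where $F\neq0$ is separable, $E$ acts by multiplication and $\tau_y$ acts by translation. By covariance, each $g\in G$ determines a measurable function $c(g,\cdot)$ on $O\cap g^{-1}O$, with values in the unitary group of $F$, such that
\begin{equation}\label{cocycle}
(\pi(g)f)(gy)=|\det g'(y)|^{-1/2}c(g,y)f(y)
\end{equation}
for $f$ supported in $O\cap g^{-1}O$. For fixed $g_1,g_2$ and $a$, we have $c(g_1g_2,y)=c(g_1,g_2y)c(g_2,y)$ and $c(\tau_a,y)=1$ for almost all $y$ where these terms are defined. Moreover,
\begin{equation}\label{local}
c(g,\cdot)=1\ \text{ a.e. on }\langle U_1,\dots,U_k\rangle\subset O\quad\text{if }g\in G_V\text{ and }V\cap\textstyle\bigcup_iU_i=\emptyset,
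\end{equation}
because $P_VP_{U_1}\cdots P_{U_k}=0$.

To get a representation of $S$ we must evaluate $c(h,\cdot)$ at the single point $x_0=0$. Let $D_\delta\subset O$ be the product of the $k$ balls of radius $\delta/5$ centred at $0$. For a bounded measurable $F$-valued function $\varphi$ defined near $0$, put
\[
\|\varphi\|_*=\limsup_{\delta\to0}\Big(\frac1{\operatorname{vol}D_\delta}\int_{D_\delta}\|\varphi(y)\|^2dy\Big)^{1/2}.
\]
This is a seminorm. Its vanishing is preserved by local diffeomorphisms fixing $0$. Let $S_0$ be the set of $h\in S$ for which there is a unitary operator $\sigma(h)$ with $\|c(h,\cdot)u-\sigma(h)u\|_*=0$ for all $u\in F$. By the cocycle identity, $S_0$ is a subgroup and $\sigma$ is a homomorphism on it. Since $c(h(g,y),z)=c(g,y+z)$ for almost all $z$, the Lebesgue differentiation theorem gives, for each $g\in G$,
\begin{equation}\label{lebesgue}
h(g,y)\in S_0\quad\text{and}\quad\sigma(h(g,y))=c(g,y)\qquad\text{for almost all }y\in O\cap g^{-1}O.
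\end{equation}

\begin{lemm}\label{jets}
For $u\in F$ and $\varepsilon>0$ there is $q$ such that $\|c(h,\cdot)u-u\|_*\le\varepsilon$ for all $h\in N_q$.
\end{lemm}
\begin{proof}
Let $v\in L^2(O;F)$ equal $u$ on the cube $[-3,3]^{kn}$ and $0$ elsewhere. Let $C\subset M$ be the union of the cubes $[-2,2]^n\subset W_i$, and let $\varepsilon'>0$. By continuity there is $q\ge1$ such that $\|\pi(g)v-v\|\le\varepsilon'$ for all $g$ that are supported in $C$ and sufficiently $C^q$-close to the identity.

An element $h\in N_q$ is the time-one map of a time-dependent vector field that is $O(|t|^{q+1})$ at each $p_i$. Multiply this field by a rescaled cutoff function that equals $1$ on the $\delta/2$-balls around the $p_i$ and is supported in the $\delta$-balls. The new field has $C^q$ norm $O(\delta)$. Its time-one map is $h^\delta=h^\delta_1\cdots h^\delta_k$, where $h_i^\delta$ is supported in the $\delta$-ball around $p_i$ and $\|h^\delta-\id\|_{C^q}=O(\delta)$. For small $\delta$ the two isotopies agree on the $\delta/4$-balls. So \eqref{local} gives $c(h,\cdot)=c(h^\delta,\cdot)$ almost everywhere on $D_\delta$.

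Let $\Lambda=2\delta\bZ^n\cap[-1,1]^n$, and let $g^\delta$ be the product of the translates of $h_i^\delta$ in $W_i$ by all elements of $\Lambda$, for $i=1,\dots,k$. These translates have disjoint supports, so $\|g^\delta-\id\|_{C^q}=O(\delta)$. By \eqref{local} again, $c(g^\delta,y)=c(h,y-a)$ for $a\in\Lambda^k$ and almost all $y\in a+D_\delta$. Hence, for small $\delta$,
\[
\varepsilon'^{\,2}\ge\|\pi(g^\delta)v-v\|^2\ge\sum_{a\in\Lambda^k}\int_{a+D_\delta}\big\|c(h,y-a)u-|\det (g^\delta)'(y)|^{1/2}u\big\|^2dy .
\]
As $\delta\to0$, the determinant tends to $1$ uniformly, and $|\Lambda|^k\operatorname{vol}D_\delta$ tends to a constant $\kappa>0$ depending only on $k$ and $n$. So $\|c(h,\cdot)u-u\|_*\le\kappa^{-1/2}\varepsilon'$, and it remains to take $\varepsilon'=\kappa^{1/2}\varepsilon$.
\end{proof}

\begin{lemm}\label{all}
We have $S_0=S$.
\end{lemm}
\begin{proof}
We first show that $S=S_0N_q$ for every $q$. For $j\in J_q$ near $1$ and $y$ in a small neighbourhood of $0$, the function $c(\lambda(j),\cdot)$ depends on $j$ continuously in measure. So it has a jointly measurable version $C(j,y)$. By \eqref{lebesgue} and Fubini's theorem, we can fix $y$ arbitrarily close to $0$ such that
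\begin{equation}\label{measurable}
h(\lambda(j),y)\in S_0\quad\text{and}\quad\sigma(h(\lambda(j),y))=C(j,y)\qquad\text{for almost all $j$ near }1.
\end{equation}
The map $j\mapsto[h(\lambda(j),y)]\in L_q$ is a local diffeomorphism at $1$ when $y=0$, and hence when $y$ is small. So the image of $S_0$ in $L_q$ contains a set of positive Haar measure. Being a subgroup, it is open. It is also dense, by \eqref{lebesgue} and because $[h(g,y)]\to[g]$ as $y\to0$ for $g\in S$. Thus it is all of $L_q$.

Now let $h\in S$, $u\in F$ and $\varepsilon>0$. Choose $q$ by Lemma \ref{jets}, and write $h=h_0h_1$ with $h_0\in S_0$ and $h_1\in N_q$. From $c(h,y)=c(h_0,h_1y)c(h_1,y)$ we get
\[
\|c(h,\cdot)u-\sigma(h_0)u\|_*\le\|c(h_1,\cdot)u-u\|_*+\|c(h_0,h_1(\cdot))u-\sigma(h_0)u\|_*\le\varepsilon.
\]
As $\varepsilon\to0$, the vectors $\sigma(h_0)u$ therefore converge to a vector $u'$ with $\|c(h,\cdot)u-u'\|_*=0$. The map $u\mapsto u'$ is a linear isometry. The corresponding map for $h^{-1}$ is its inverse. So $h\in S_0$.
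\end{proof}

\begin{theo}\label{finiterank}
Every irreducible representation of finite rank $k\ge1$ is equivalent to $T(k,\sigma)$ for some irreducible unitary representation $\sigma$ of some $L_q$.
\end{theo}
\begin{proof}
The sets $gO$, $g\in G$, cover $X$, and $\pi(g)^{-1}$ identifies $E(gO)H$ with $L^2(O;F)$. By \eqref{cocycle} and \eqref{lebesgue}, these identifications are related on overlaps by the operators \eqref{induced}. If $F'\subset F$ is a closed $\sigma(S)$-stable subspace, then the vectors that are $F'$-valued in all these identifications form a closed invariant subspace of $H$. Its intersection with $E(O)H$ is $L^2(O;F')$. Hence $\sigma$ is irreducible.

Let $u\in F$ be a unit vector. By Lemmas \ref{jets} and \ref{all}, there is $q$ with $\|\sigma(h)u-u\|\le\frac12$ for all $h\in N_q$. The vector of least norm in the closed convex hull of $\sigma(N_q)u$ is nonzero and fixed by $N_q$. As $N_q$ is normal, it acts trivially on $F$. So $\sigma$ is a representation of $L_q$. It is measurable on a nonempty open set by \eqref{measurable}, hence everywhere, and it is continuous by Lemma \ref{classical}(2). The local identifications now glue to an equivalence $\pi\cong T(k,\sigma)$.
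\end{proof}

For completeness we also prove the converse (cf. \cite{Ki,VGG}).

\begin{prop}\label{converse}
Let $\sigma$ be irreducible. Then $T(k,\sigma)$ is smooth, irreducible and of rank $k$, and it determines $\sigma$ up to equivalence.
\end{prop}
\begin{proof}
The map $(g,y)\mapsto[h(g,y)]\in L_q$ is smooth. So $f\otimes u$ is a smooth vector whenever $f\in C_c^\infty(O)$ and $u$ is smooth for $L_q$. The translates of these vectors span a dense subspace.

We claim that $P_U$ is multiplication by the indicator function of $X_U=\{x\mid x\cap U\neq\emptyset\}$. Since $G_{M\setminus x_0}\subset N_q$, the group $G_U$ fixes all sections supported off $X_U$. Conversely, a $G_U$-fixed section $f$ defines a finite $G_U$-invariant measure $Z\mapsto\int_X|x\cap Z|\,\|f(x)\|^2$ on $M$. A small ball in $U$ has infinitely many disjoint $G_U$-translates, so this measure vanishes on $U$. Thus $f=0$ on $X_U$, and the claim follows. In particular the rank is $k$.

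By the claim, an intertwining operator $I$ from $T(k,\sigma)$ to $T(k,\sigma')$ commutes with the indicator functions of boxes, and hence with all multiplication operators. Over $O$ it also commutes with translations, so it has the form $1\otimes I_0$. For $g\in S$, formula \eqref{induced} gives $I_0\sigma(h(g,y))=\sigma'(h(g,y))I_0$ for almost all $y$ near $0$. By continuity this holds at $y=0$, so $I_0$ intertwines $\sigma$ and $\sigma'$. The translates of $O$ cover $X$, so $I_0$ determines $I$. Schur's lemma completes the proof.
\end{proof}

\section{Main results}

It remains to show that a small representation has finite rank. We consider in turn the group algebra, the enveloping algebra and the growth condition.

\begin{lemm}\label{regular}
Suppose that $\pi$ has infinite rank. Then for every finite set $\Phi\subset G$ there is $v\in H$ such that the vectors $\pi(g)v$, $g\in\Phi$, are orthonormal.
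\end{lemm}
\begin{proof}
It suffices to find, for given $g_1,\dots,g_m\ne1$, a unit vector $v$ orthogonal to all $\pi(g_i)v$. Each $g_i$ moves the points of a nonempty open set. So there are balls $U_i$ such that the $2m$ sets $U_i$, $g_iU_i$ are disjoint. For $a_i\in\cA(U_i)$, put $a_i'=\pi(g_i)a_i\pi(g_i)^{-1}\in\cA(g_iU_i)$.

Suppose that $\prod_i(a_i-a_i')=0$ for all choices of $a_i$. Choose noncommuting elements $h_i,\tilde h_i\in G_{U_i}$, put $a_i=\pi(h_i)$, and take commutators with $\pi(\tilde h_1),\dots,\pi(\tilde h_m)$ successively. We get $\prod_i(\pi(\tilde h_ih_i)-\pi(h_i\tilde h_i))=0$. Multiplying by $\prod_i\pi(h_i\tilde h_i)^{-1}$ gives a contradiction with Lemma \ref{test}.

A von Neumann algebra is the norm closed span of its projections. Hence $\prod_i(e_i-e_i')\neq0$ for some projections $e_i\in\cA(U_i)$. Expand this product using $e_i-e_i'=e_i(1-e_i')-(1-e_i)e_i'$. After replacing some $e_i$ by $1-e_i$, we find that the projection $\prod_ie_i(1-e_i')$ is nonzero. A unit vector $v$ in its range satisfies $e_i'v=0$ and $e_i'\pi(g_i)v=\pi(g_i)v$, as required.
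\end{proof}

\begin{lemm}\label{envel}
Every nonzero proper two-sided ideal $I$ of $U(\fg)$ contains a product $\xi_1\cdots\xi_m$, where $0\neq\xi_i\in\fg_{U_i}$ and the $U_i$ are disjoint balls.
\end{lemm}
\begin{proof}
Take $0\ne a\in I$, of PBW degree $m\ge1$. Its symbol is a nonzero section $s$ of the complexified exterior tensor power of $TM$ on $M^m$. Choose disjoint balls $U_i$ such that $s\ne0$ on $U_1\times\dots\times U_m$.

For $\eta_i\in\fg_{U_i}$, apply $\ad\eta_1\cdots\ad\eta_m$ to $a$. Since $[\eta_j,[\eta_i,\fg]]=0$ for $i\ne j$, the terms of lower degree disappear. The result lies in the complexification of $\fg_{U_1}\cdots\fg_{U_m}\cong\fg_{U_1}\otimes\dots\otimes\fg_{U_m}$, and is a nonzero multiple of $(\ad\eta_1\otimes\dots\otimes\ad\eta_m)s$. No nonzero vector field on $U_i$ commutes with $\fg_{U_i}$, so the result is nonzero for suitable $\eta_i$.

Thus $I$ contains a nonzero tensor. We may apply to its $i$-th factor any element of the complex associative algebra $\cD_i$ generated by $\ad\fg_{U_i}$. So it suffices to prove the following: for a nonzero finite dimensional space $Z\subset\bC\otimes\fg_{U_i}$, some $D\in\cD_i$ maps $Z$ onto the line spanned by a nonzero real vector field.

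The second order differentiator of \cite{BF} acts by
\[
\big(\ad(f^2\eta)\ad\eta-2\ad(f\eta)\ad(f\eta)+\ad\eta\,\ad(f^2\eta)\big)\xi=-4\,\eta(f)\,\xi(f)\,\eta
\]
for $f\in C^\infty(U_i)$ and $\eta\in\fg_{U_i}$, as one checks from $[f\eta,\xi]=f[\eta,\xi]-\xi(f)\eta$. Take $\eta=\chi\ptl_l$ and $f=t_l$ or $f=t_l+t_j$, and polarize in $\chi$. It follows that $\cD_i$ contains all compactly supported bundle endomorphisms. Composing these with the operators $\ad(\chi\ptl_l)$, we obtain all compactly supported differential operators on vector fields.

Choose $D\in\cD_i$ with $D(Z)\ne0$ of least dimension. Composing with a matrix unit, we may assume that $D(Z)$ consists of fields $\varphi\ptl_1$. Fix a nonzero one, $\varphi_1\ptl_1$. The operators $\varphi\mapsto\varphi_1\ptl_l\varphi-\varphi\,\ptl_l\varphi_1$ annihilate it, so by minimality they annihilate $D(Z)$. Hence each quotient $\varphi/\varphi_1$ is constant on a small ball where $\varphi_1\ne0$. Multiplication by $\psi/\varphi_1$, where $\psi\neq0$ is a real bump function in that ball, maps $D(Z)$ onto $\bC\psi\ptl_1$.
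\end{proof}

\begin{lemm}\label{lower}
An irreducible representation of finite functional dimension has finite rank.
\end{lemm}
\begin{proof}
Let $v,\rho,r,d$ be as in \eqref{growth}, and suppose that the rank is at least $k$. The supremum of all products $P_{U_1}\cdots P_{U_k}$ over disjoint open sets is nonzero and commutes with $\pi(G)$, so it equals $1$. By \eqref{join}, there are disjoint balls $U_i$ of diameter less than $\rho$ with $P_{U_1}\cdots P_{U_k}v\ne0$.

Using a chart and Lemma \ref{affine}, choose $\xi_i,\zeta_i\in\fg_{U_i}$ corresponding to the dilation field and to $\ptl/\ptl t_1$. Then
\begin{equation}\label{axb}
e^{s\xi_i}e^{b\zeta_i}e^{-s\xi_i}=e^{e^sb\,\zeta_i}\qquad(s,b\in\bR).
\end{equation}
Let $Q_i$ be the projection onto the orthogonal complement of the vectors fixed by the flow of $\zeta_i$. By simplicity, $P_{U_i}$ is the supremum of the $G_{U_i}$-conjugates of $Q_i$. So, after changing the charts by elements of $G_{U_i}$, we have $Q_1\cdots Q_kv\ne0$.

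For $b\in\bR^k$, put $g_b=\prod_ie^{b_i\zeta_i}$. By Gronwall's inequality, the $C^r$ norm of $e^{s\xi_i}$ in the chosen chart grows at most exponentially in $|s|$, at a rate depending only on $n$ and $r$. A change of chart multiplies this rate by at most $r$. Apply \eqref{axb} with $s=\log|b_i|$ to the isotopy $t\mapsto g_{tb}$. We get
\[
g_b\in\Gamma_{cL^\kappa}\qquad\text{whenever }L\ge1\text{ and }\max_i|b_i|\le L.
\]
Here $\kappa$ depends only on $n$ and $r$, while $c$ and the compact set $C$ do not depend on $b$ or $L$.

Let $E'$ be the spectral measure on $\bR^k$ of the representation $b\mapsto\pi(g_b)$. By \eqref{axb}, its null sets are invariant under positive dilations of the coordinates. So $E'$ is absolutely continuous on $(\bR\setminus\{0\})^k$, and $E'((\bR\setminus\{0\})^k)v=Q_1\cdots Q_kv\ne0$. Choose a Borel set $Z$, contained in a unit cube, such that $w=E'(Z)v$ is nonzero and has bounded spectral density. Parseval's identity for Fourier series gives a constant $c'$ with
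\[
\sum_{b\in\bZ^k}|\langle\pi(g_b)w,z\rangle|^2\le c'\|z\|^2\qquad(z\in H).
\]

Let $\varepsilon=\|w\|/2$, and let $V$ be a subspace within distance $\varepsilon$ of all $\pi(g_b)v$ with $b\in\{1,\dots,L\}^k$. Then $E'(Z)V$ is within distance $\varepsilon$ of the corresponding vectors $\pi(g_b)w$. Summing the last inequality over an orthonormal basis of $E'(Z)V$, we find $\frac34\|w\|^2L^k\le c'\dim V$. Comparison with \eqref{growth} gives $k\le\kappa d$.
\end{proof}

\begin{lemm}\label{upper}
Every Kirillov representation has finite functional dimension.
\end{lemm}
\begin{proof}
This is clear for the trivial representation. For $T(k,\sigma)$, with $\sigma$ a representation of $L_q$, take $v=f\otimes u\neq0$, where $f\in C_c^\infty(O)$ and $u$ is a smooth vector. Take $r=q+1$. Choose $\rho$ so small that the isotopies defining $\Gamma_R$ keep $\supp f$ inside a fixed compact subset of $O$. Below, ``polynomial'' means bounded by a constant times a power of $R$, with exponent depending only on $n,k,q$.

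Give $J_q$ and $L_q$ matching left invariant metrics. Then $l\mapsto\sigma(l)u$ is Lipschitz on $L_q$. The group $J_q$ is algebraic, so its metric is comparable with the Euclidean metric on Taylor coefficients, up to a polynomial in the coefficients of $j^{\pm1}$.

Let $(g_t)$ be an isotopy as in the definition of $\Gamma_R$, and let $y\in\supp f$. The path $t\mapsto[h(g_t,y)]$ is the lift to $L_q$ of its image $j(t,y)$ in $J_q$. The coefficients of $j(t,y)^{\pm1}$ and their first derivatives in $(t,y)$ are polynomially bounded. By \eqref{induced}, the function $T(g_1)v$ has a polynomial Lipschitz constant.

For a fixed small $\delta>0$, all the endpoints $j(1,y)$ lie in polynomially many $\delta$-balls of $J_q$. Only polynomially many lifts of each ball contain a point $[h(g_1,y)]$. Indeed, the identity component of $J_q$ has fundamental group $\pi_1(SO(n))^k$, which is finite for $n\ne2$. For $n=2$, the lift is determined by the winding numbers of the first columns of the $k$ linear parts of $j(t,y)$, and these are polynomially bounded.

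So there is a subspace $F_R\subset F$ of polynomial dimension within distance $O(\delta)$ of all the vectors $\sigma(h(g_1,y))u$. Choose $\delta$ small in terms of $\varepsilon$. Then each $T(g_1)v$ is within distance $\varepsilon$ of an $F_R$-valued step function on a fixed grid of polynomially many cubes. This proves \eqref{growth}.
\end{proof}

We can now state the classification.

\begin{theo}\label{main}
Let $\pi$ be an irreducible unitary representation of $G$. The following are equivalent.
\begin{enumerate}
\item $\pi$ is a Kirillov representation.
\item $\pi$ has finite functional dimension.
\item $\pi$ has finite rank.
\item The operators $\pi(g)$, $g\in G$, are linearly dependent.
\item $\pi$ does not weakly contain the regular representation of $G$, regarded as a discrete group.
\item $\pi$ is smooth and $d\pi$ is not injective on $U(\fg)$.
\end{enumerate}
If these hold and $\pi$ is nontrivial, then $\pi\cong T(k,\sigma)$, where $k$ is the rank of $\pi$ and $\sigma$ is unique up to equivalence.
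\end{theo}
\begin{proof}
The equivalence of (1) and (3), and the last assertion, follow from Theorem \ref{finiterank} and Proposition \ref{converse}. Lemmas \ref{upper} and \ref{lower} give (1)$\Rightarrow$(2)$\Rightarrow$(3). Lemma \ref{test} gives (3)$\Rightarrow$(4). The regular representation is faithful on the group algebra, so (4)$\Rightarrow$(5). Lemma \ref{regular} gives (5)$\Rightarrow$(3). Finally, (1)$\Rightarrow$(6) follows from Proposition \ref{converse} and Lemma \ref{test}, and (6)$\Rightarrow$(3) from Lemmas \ref{envel} and \ref{test}.
\end{proof}

The classical meaning of finite functional dimension leads to the same representations.

\begin{coro}\label{diffop}
Let $\pi$ be smooth and irreducible. Suppose that a dense $\fg$-submodule of $H^\infty$ can be realized as a space of smooth sections of a vector bundle of finite rank over a finite dimensional manifold, so that all $d\pi(\xi)$ are differential operators of order at most some fixed $N$. Then $\pi$ is a Kirillov representation.
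\end{coro}
\begin{proof}
Consider the standard polynomial $s_m(D_1,\dots,D_m)=\sum_{\nu}\operatorname{sgn}(\nu)D_{\nu(1)}\cdots D_{\nu(m)}$ in differential operators of order at most $N$. In local coordinates, each of its coefficients at a point is an alternating form in the jets of the coefficients of the $D_i$, involving at most $mN$ derivatives in total. Let $c$ be the number of jet coordinates of order at most $2N$. A wedge product of $m$ distinct jet coordinates involves at least $(m-c)(2N+1)$ derivatives. Hence $s_m$ vanishes on these operators for all large $m$.

Choose disjoint balls $U_i$ and noncommuting fields $\xi_i,\eta_i\in\fg_{U_i}$. Then
\[
s_{2m}(\xi_1,\eta_1,\dots,\xi_m,\eta_m)=m!\,[\xi_1,\eta_1]\cdots[\xi_m,\eta_m]
\]
is nonzero in $U(\fg)$. For large $m$ it annihilates a dense subspace, and hence, by taking adjoints twice, all of $H^\infty$. So condition (6) holds.
\end{proof}

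We close with the analogue of the classification of cuspidal modules in \cite{BF,CLL}. It applies, for example, to $M=S^n$ and $K=SO(n+1)$.

\begin{coro}
Let a compact connected Lie group $K$ act smoothly and transitively on $M$. Let $\pi$ be a nontrivial smooth irreducible representation of $G$ whose $K$-multiplicities are bounded by a polynomial in the highest weight. Then $\pi\cong T(1,\sigma)$ for some $\sigma$.
\end{coro}
\begin{proof}
Fix $0\ne v\in H^\infty$. There are $r$ and $c$ with $\|d\pi(\xi)v\|\le c\|\xi\|_{C^{r-1}}$ for all $\xi\in\fg$. For $\zeta$ in the Lie algebra of $K$ and $g\in\Gamma_R$, the norm
\[
\|d\pi(\zeta)\pi(g)v\|=\|d\pi(g^{-1}_*\zeta)v\|
\]
is then polynomially bounded in $R$. So $\pi(g)v$ is within distance $\varepsilon$ of the sum of the $K$-isotypic components whose Casimir eigenvalue is at most $\varepsilon^{-2}$ times a fixed polynomial in $R$. This gives \eqref{growth}, and hence $\pi\cong T(k,\sigma)$.

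Suppose that $k\ge2$. The diameter of $x\in X_k$, for a $K$-invariant metric on $M$, is a bounded $K$-invariant function whose level sets have measure zero. Multiplication by it has no eigenvector, but it preserves the finite dimensional $K$-isotypic components. This contradiction shows that $k=1$.
\end{proof}

\end{document}
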